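# Collapsed Five-Manifolds and Gromov's Gap Conjecture for Minimal Volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Gromov's gap conjecture for the minimal volume of closed five-manifolds. More strongly, a closed five-manifold has zero minimal volume once it is sufficiently collapsed, either with bounded sectional curvature or with Ricci curvature bounded below and a uniformly Reifenberg universal cover. No bound on diameter or total volume is needed. The main step is that a closed five-manifold with an F-structure of positive rank also carries a polarized one. This statement fails in dimension four and in every dimension above five.

## 0. Introduction

The minimal volume of a closed manifold $M$ is
$$\operatorname{MinVol}(M)=\inf\{\operatorname{vol}(M,g):\ |\sec_g|\le 1\}.$$
It was introduced by Gromov [Gr]. His *gap conjecture* predicts a constant $\epsilon(n)>0$ such that $\operatorname{MinVol}(M^n)<\epsilon(n)$ implies $\operatorname{MinVol}(M^n)=0$ (cf. [Ro2], [Lö]).

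By Cheeger–Gromov ([CG1,2]), a manifold with $|\sec|\le1$ and everywhere small injectivity radius carries an F-structure of positive rank, i.e., a compatible system of local torus actions without fixed points. If the structure is polarized, i.e., the actions are locally free, then the minimal volume vanishes. In dimension three one can always pass to a polarized substructure, so the conjecture holds. In dimension four this is no longer possible, and the conjecture was proved by Rong [Ro1] using the smallness of the total volume.

For $n\ge5$, Cheeger–Rong [CR] proved a weak version, in which $\epsilon$ also depends on a diameter bound. Paternain–Petean [PP] constructed F-structures, in many cases polarized, on simply connected five-manifolds. To our knowledge, the conjecture has remained open in dimension five (cf. [So, Section 1.2]).

Our main results are the following. Manifolds are connected and need not be orientable.

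**Theorem A** (Gap for minimal volume). *There is a constant $\epsilon>0$ such that a closed $5$-manifold $M$ has $\operatorname{MinVol}(M)=0$ if either of the following holds:*

*(A1) $\operatorname{MinVol}(M)<\epsilon$.*

*(A2) $M$ has a metric with $|\sec|\le1$ and $\operatorname{injrad}(x)<\epsilon$ for all $x\in M$.*

Condition (A2) is local, and it allows the total volume to be arbitrarily large. Theorem A follows from a topological result.

**Theorem B** (Polarization). *A closed $5$-manifold that admits an F-structure of positive rank admits a polarized F-structure.*

**Remark 0.1.** For a closed $5$-manifold, three properties are therefore equivalent: collapsing with bounded sectional curvature, having a polarized F-structure, and having zero minimal volume. The polarized structure is in general not a substructure of the given one (see Example 0.3).

A point $x$ of a Riemannian $n$-manifold is *$(\delta,\rho)$-Reifenberg* if, for all $0<r\le\rho$, the ball $B(x,r)$ is within Gromov–Hausdorff distance $\delta r$ of an $r$-ball in $\mathbb R^n$. Huang–Kong–Rong–Xu [HKRX] studied collapsed manifolds with a lower Ricci bound whose universal cover consists of such points. Their idea is to apply Perelman's pseudo-locality on the cover, and to let the smoothed metric descend. Combined with Theorem B, it gives the following.

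**Theorem C** (Ricci bounded covering geometry). *There is $\delta>0$, and for each $\rho>0$ there is $\epsilon(\rho)>0$, with the following property. Let $M$ be a closed Riemannian $5$-manifold such that*
$$\operatorname{Ric}_M\ge-4,\qquad \operatorname{vol}(B(x,1))<\epsilon(\rho)\quad\forall\,x\in M,$$
*and such that all points of the universal cover are $(\delta,\rho)$-Reifenberg. Then $M$ admits a polarized F-structure, and $\operatorname{MinVol}(M)=0$.*

**Remark 0.2.** Under these hypotheses, [HKRX, Theorem D] gives a mixed nilpotent structure in every dimension. Minimal volume is not considered there. The passage from such a structure to a collapse of the total volume is the new part of this paper.

Let us outline the proof of Theorem B. The singular orbits of an F-structure on a five-manifold come in families with at most two parameters. Along a one-parameter family the orbits are surfaces, which leaves room to pass from one locally free subaction to another.

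The difficulty is a three-dimensional stratum $Z$ on which a local $T^2$-action has circle orbits. Unipotent holonomy along $Z$ may prevent any consistent choice of a circle transverse to the isotropy. This is the obstruction known from dimension four ([CG1], [Ro1]).

We move the obstruction onto finitely many tori and Klein bottles in $Z$. On a finite cover of a neighborhood of each one, we construct a circle action that is *not contained in the given structure*, and we let it descend. The new circle connects the incompatible choices on the two sides. Choosing subactions along the singular set follows [Ro1] and [CR]; it is the new circle that replaces their hypotheses on volume and diameter. Ricci flow is needed only for Theorem C.

**Example 0.3** (Januszkiewicz, Gromov). There is a closed oriented $4$-manifold $J$ of nonzero signature with an F-structure of positive rank ([CG1, Example 1.9]). By Chern–Weil theory, $\operatorname{MinVol}(J)>0$. The induced structure on $J\times S^1$ has no polarized substructure, since one would restrict to $J$. So the proof of Theorem B must add symmetry.

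If $B$ is a closed oriented hyperbolic manifold of dimension $n-4\ge2$, then $J\times B$ collapses with bounded curvature, while $\operatorname{MinVol}(J\times B)>0$ by Gromov's smoothing argument (see the Appendix). Thus five is the only dimension $n\ge4$ in which Theorem B, or the case (A2) of Theorem A, holds. We make no claim about the gap conjecture itself for $n\ge6$.

The paper has three further parts.

Section 1 collects what we need about F-structures and Ricci flows.

Section 2 contains the proofs of Theorems A–C.

The Appendix gives, for completeness, a proof of the volume collapse of polarized structures and of the lower bound in Example 0.3.

## 1. Preliminaries

Throughout this section $M$ is a closed $n$-manifold.

### a. F-structures and collapsing

We describe F-structures by their vector fields. A *chart* $(U,\mathfrak t)$ of dimension $k$ consists of an open set $U$ and a locally constant sheaf $\mathfrak t$ of $k$-dimensional spaces of germs of commuting vector fields on $U$. We require that each point of $U$ have a neighborhood $V\subset U$ with a connected finite normal cover $\tilde V$, on which $\mathfrak t$ lifts to the generators of an effective $T^k$-action without fixed points.

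The images of the $T^k$-orbits are the *$\mathfrak t$-orbits*. They are closed connected submanifolds, and the holonomy of $\mathfrak t$ along each of them is finite. A space of germs at $x$ is *free* if its evaluation map to $T_xM$ is injective.

**Definition 1.1.** A *regular atlas* is a finite family of charts $(U_i,\mathfrak t_i)$ covering $M$ such that:

(1.1.1) At each point of $U_i\cap U_j$, one of $\mathfrak t_i,\mathfrak t_j$ contains the other.

(1.1.2) $U_i\cap U_j$ is a union of $\mathfrak t_i$-orbits, and also of $\mathfrak t_j$-orbits.

It is *polarized* if all stalks of all charts are free.

A regular atlas defines an F-structure of positive rank. Conversely, every F-structure of positive rank has such an atlas ([CG1, Section 1]). If an individual chart there has fixed points, we delete them from its domain, since they are covered by charts of larger dimension.

**Theorem 1.2** ([CG1,2]). *There is $\epsilon_0(n)\in(0,1)$ such that:*

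*(1.2.1) If $M$ has a metric with $|\sec|\le1$ and $\operatorname{injrad}<\epsilon_0(n)$ everywhere, then $M$ has an F-structure of positive rank.*

*(1.2.2) If $M$ has a polarized regular atlas, then $\operatorname{MinVol}(M)=0$.*

### b. Ricci flows on the universal cover

**Theorem 1.3** ([HKRX, Lemma 1.11 and Remark 1.13], based on [Pe]). *There are $\delta(n)>0$ and $T=T(n,\rho)\in(0,\frac14]$ with the following property. Suppose that $\operatorname{Ric}_g\ge-(n-1)$ and that all points of the universal cover of $(M,g)$ are $(\delta(n),\rho)$-Reifenberg. Then the Ricci flow $g(t)$ starting from $g$ exists on $[0,T]$, and*
$$|\sec_{g(T)}|\le T^{-1},\qquad B_{g(T)}(x,\sqrt T)\subset B_g(x,2\sqrt T)\quad\forall\,x\in M.$$

### c. Lattices and invariant functions

In a chart $(U,\mathfrak t)$, averaging over the local tori turns a function or metric $h$ on $U$ into a $\mathfrak t$-invariant one, denoted $\operatorname{Av}h$. This does not depend on the local covers.

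A germ $X\in\mathfrak t_x$ is *rational* if $\exp X$ has finite order in the local torus. Since the covers are finite, this means that the flow of $X$, continued along its trajectories, is the identity near $x$ at some positive integer time. So rationality depends neither on the cover nor on which chart of a regular atlas is used.

A subspace is *rational* if it is spanned by rational germs, i.e., if it generates a closed subtorus. The kernel of $\mathfrak t_x\to T_xM$ is a proper rational subspace, and it is locally constant along each orbit.

**Lemma 1.4.** *The holonomy of a chart $(U,\mathfrak t)$ preserves a lattice $\Lambda\subset\mathfrak t$ of rational germs.*

*Proof.* Let $\hat U$ be the holonomy cover of a component of $U$. There $\mathfrak t$ generates an $\mathbb R^k$-action, which is isometric for the lift of an averaged metric. A local cover $\tilde V$ maps equivariantly onto an open subset of $\hat U$. Hence some lattice acts trivially on this open set, and therefore on $\hat U$. The kernel $\Lambda$ of the action is discrete, so it is a lattice containing the previous one with finite index. Deck transformations normalize the action, and thus preserve $\Lambda$. ∎

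**Lemma 1.5** (cf. [CG1, Section 1]). *If $M$ has a regular atlas, then it has one of the form $(U_k,\mathfrak t_k)_{k=1}^n$, where $\dim\mathfrak t_k=k$ and some $U_k$ may be empty, such that:*

*(1.5.1) $U_k=\{f_k>0\}$ for a smooth partition of unity $f_1,\dots,f_n$.*

*(1.5.2) All $f_j$ are $\mathfrak t_k$-invariant on $U_k$.*

*(1.5.3) There is a metric on $M$ for which all $\mathfrak t_k$ consist of Killing fields.*

*If the first atlas is polarized, so is the second.*

*Proof.* Charts of equal dimension agree on their overlaps, so we merge them into charts $(U_k,\mathfrak t_k)$. Choose $\mathfrak t_k$-invariant functions $0\le h_k\in C_c^\infty(U_k)$ with $\sum h_k>0$. For $k=n,\dots,1$ in turn, put
$$f_k=P_n\cdots P_{k+1}h_k,\qquad P_kh=(1-\chi_k)h+\chi_k\operatorname{Av}_kh.$$
Here $\chi_k\in C_c^\infty(U_k,[0,1])$ is $\mathfrak t_k$-invariant and equals $1$ on $\operatorname{supp}f_k$.

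The operator $P_l$ maps nonnegative functions to nonnegative functions and does not shrink the set where they are positive. For $j<l$, it preserves compact support in $U_j$, by (1.1.2). It also preserves $\mathfrak t_j$-invariance on any open subset of $U_j$, because $\chi_l$ and $\operatorname{Av}_lh$ are invariant under $\mathfrak t_l\supset\mathfrak t_j$. Finally, $P_lh$ is $\mathfrak t_l$-invariant on $\{f_l>0\}$.

It follows that $f_k$ has compact support in $U_k$ and is $\mathfrak t_j$-invariant for $j\le k$. In particular $\chi_k$ exists. Moreover, $f_k$ is $\mathfrak t_l$-invariant on $\{f_l>0\}$ for $l>k$. Divide the $f_k$ by their sum and replace $U_k$ by $\{f_k>0\}$. For (1.5.3), apply $P_n\cdots P_1$ to any metric. ∎

## 2. Proof of Theorems A–C

### a. A criterion for polarization

Fix a regular atlas $(U_i,\mathfrak t_i)$ on a closed manifold $M$. Let $\mathfrak t_x$ denote the largest of its stalks at $x$.

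A *leaf partition* is an equivalence relation with closed graph in $M\times M$, whose classes we call *leaves*, with two properties. Every orbit of every chart lies in a leaf, and every $U_i$ is *saturated*, i.e., a union of leaves. The space of leaves is compact Hausdorff. Hence a compact saturated set has arbitrarily small saturated open neighborhoods.

A *subsheaf along* $C\subset M$ is a family of nonzero rational subspaces $\mathfrak a_x\subset\mathfrak t_x$, $x\in C$, which locally has a basis given by the germs of fixed vector fields.

If $C$ is compact, a subsheaf along $C$ extends to a neighborhood of $C$. Indeed, cover $C$ by finitely many open sets $G_p\Subset G'_p$ with an extension on each $G_p'$. The set where two extensions have equal stalks is open. So near $C$ the extensions agree on every $\overline G_p\cap\overline G_q$.

**Lemma 2.1.** *Given a leaf partition, let $S$ be a compact saturated set outside of which $\mathfrak t_x$ is free. Suppose that $S$ is a finite union of compact saturated sets $C_a$, with subsheaves $\mathfrak a_a$ along $C_a$, such that*
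$$\sum_{a:\ x\in C_a}\mathfrak a_{a,x}\quad\text{is free for every }x\in S.\tag{2.1.1}$$
*Then $M$ has a polarized regular atlas.*

*Proof.* Extend each $\mathfrak a_a$ to a neighborhood of $C_a$. Every $x\in S$ has a neighborhood $G_x$ on which the sum in (2.1.1) stays free, and whose closure misses each $C_b$ that does not contain $x$. Cover $S$ by finitely many $G_x$. Choose saturated open sets $V_b\supset C_b$, inside the domain of $\mathfrak a_b$, that miss those selected $G_x$ for which $x\notin C_b$.

Add the pairs $(U_i\setminus S,\mathfrak t_i)$ to the family $(V_a,\mathfrak a_a)$. The enlarged family covers $M$, and $\sum_{a:\,x\in V_a}\mathfrak a_{a,x}$ is free at every $x$. On $S$ this follows from the choice of the $V_b$. Off $S$ it holds because the sum lies in $\mathfrak t_x$.

It remains to make the sheaves nested. Take a continuous partition of unity $\psi_a$ that is constant on leaves and subordinate to $\{V_a\}$. For a nonempty set $I$ of indices, put
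$$V_I=\Big\{\min_{a\in I}\psi_a>\max_{b\notin I}\psi_b\Big\},\qquad \mathfrak a_I=\sum_{a\in I}\mathfrak a_a,$$
where an empty maximum is $0$. The $V_I$ are saturated open sets covering $M$. If $V_I$ meets $V_{I'}$, then $I\subset I'$ or $I'\subset I$.

Let $x\in V_I$, and choose $i$ with $\mathfrak t_x=\mathfrak t_{i,x}$. By saturation, the $\mathfrak t_i$-orbit $O$ of $x$ lies in $V_I$, and $\mathfrak t=\mathfrak t_i$ along $O$. Thus $\mathfrak a_a\subset\mathfrak t_i$, for $a\in I$, on an invariant tube around $O$. On a finite cover of this tube, the $\mathfrak a_a$ are constant rational subspaces of $\mathfrak t_i$. Hence $\mathfrak a_I$ generates a subtorus, which acts locally freely.

After splitting $V_I$ according to the locally constant function $\dim\mathfrak a_I$, we obtain charts with free stalks satisfying (1.1.1). Their orbits are connected and lie in leaves, which gives (1.1.2). ∎

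### b. The singular set in dimension five

From now on $n=5$, and $U_k,\mathfrak t_k,f_k$ are as in Lemma 1.5. Let $\mathfrak h_{k,x}$ be the kernel of $\mathfrak t_{k,x}\to T_xM$, and put
$$S_k=\{x\in U_k:\ \mathfrak h_{k,x}\ne0\}.$$
Then $S_k$ is closed in $U_k$, and $S_j\cap U_k\subset S_k$ for $j<k$.

Let $O\subset S_k$ be a $\mathfrak t_k$-orbit of dimension $d\ge1$. In a local cover, the isotropy torus $T^{k-d}$ acts effectively on the slice $\mathbb R^{5-d}$, so $2(k-d)\le5-d$. Hence $S_1=S_5=\emptyset$, and $f_5=0$ on every $S_k$. The slice theorem leaves four cases.

* $(k,d)=(4,3)$. The orbit $O$ is isolated in $S_4$.
* $(k,d)=(3,2)$. Near $O$, the set $S_3$ is a $3$-dimensional submanifold made of $2$-dimensional orbits, and $\mathfrak h_3$ is locally constant on it.
* $(k,d)=(3,1)$. The isotropy torus acts on $\mathbb C^2$ as the standard $T^2$. The other singular orbits near $O$ pass through the two axes and have type $(3,2)$.
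* $(k,d)=(2,1)$. Near $O$, the set $S_2$ is locally the zero set of a Killing field. It is either $O$ itself or a totally geodesic $3$-manifold, and $\mathfrak h_2$ is locally constant on it.

Let $Z$ be the union of the $3$-dimensional components of $S_2$.

Call an orbit in $S_3$ *ordinary* if it has type $(3,2)$ and is two-sided in $S_3$. An ordinary orbit $O$ has a neighborhood $O\times(-r,r)$ in $S_3$ whose slices are orbits. Near any orbit $O\subset S_3$, all other singular orbits are ordinary, because the distance to $O$ co-orients them. So the non-ordinary orbits form a locally finite family in $U_3$.

By Sard's theorem, we can fix $c\in(0,\frac15)$ that is a regular value of $f_3$ on the union of the ordinary orbits, and is not the value of $f_3$ on any non-ordinary orbit of $S_3$. The compact set $S_3\cap\{f_3=c\}$ is then a finite union of orbits.

We work with the smaller regular atlas
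$$\mathcal A=\big\{(\{f_k>c\},\mathfrak t_k)\big\}_{k=1}^5 .$$
Define the leaf through $x$ to be its $\mathfrak t_k$-orbit, where $k$ is the largest index with $f_k(x)\ge c$. By (1.5.2), these leaves partition $M$. The graph of the relation is the union over $k$ of the compact sets
$$\{(x,y):\ f_k(x)\ge c,\ y\text{ lies on the }\mathfrak t_k\text{-orbit of }x\}.$$
So it is a leaf partition for $\mathcal A$. Put
$$S=\bigcup_k\big(S_k\cap\{f_k\ge c\}\big),\qquad K=Z\cap\{f_2\ge c,\ f_3\le c,\ f_4\le c\}.$$
Let $R$ be the union of the ordinary orbits in $\{f_3>c,\ f_4<c\}$.

**Lemma 2.2.** *The following hold.*

*(2.2.1) $S$, $K$ and $R$ are saturated, $S$ and $K$ are compact, and $R$ is open in $S$. The stalks of $\mathcal A$ are free outside $S$.*

*(2.2.2) $S\setminus R$ is the union of $K$ and finitely many leaves.*

*(2.2.3) $K\cap(\{f_3=c\}\cup\{f_4=c\})$ is a finite union of leaves.*

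*(2.2.4) Along any leaf on which $f_j\ge c$, the kernel $\mathfrak h_j$ has a locally constant rational complement in $\mathfrak t_j$.*

*Proof.* For $l\ge j$, the flows of $\mathfrak t_l$ preserve $\mathfrak t_j$ and all the functions $f_i$. They therefore preserve $S_j$ and its local dimension, which gives the saturation. Near a point of $R$ we have $S=S_3$, so $R$ is open in $S$. The rest of (2.2.1) follows from the definitions.

Each of the following sets is a finite union of orbits, and so meets only finitely many leaves:

1. $S_4\cap\{f_4\ge c\}$;
2. $S_3\cap\{f_3=c\}$;
3. the union of the non-ordinary orbits in $S_3\cap\{f_3\ge c\}$;
4. $(S_2\setminus Z)\cap\{f_2\ge c\}$.

Let $x\in S$. If $f_4(x)\ge c$, then $x$ is in the first set. If $f_4(x)<c\le f_3(x)$, then $x$ is in the second or third set, or in $R$. Otherwise $x$ is in the fourth set or in $K$. This proves (2.2.2). The set in (2.2.3) is saturated and lies in the union of the first two sets.

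In (2.2.4), the leaf is a $\mathfrak t_k$-orbit with $k\ge j$. Along it, $\mathfrak t_j\subset\mathfrak t_k$ has finite holonomy, and $\mathfrak h_j=\mathfrak h_k\cap\mathfrak t_j$ is locally constant. Apply Maschke's theorem over $\mathbb Q$. ∎

### c. Cutting the singular set and adding a circle

We first choose a circle transverse to the isotropy on all of $K$ except a closed surface.

**Lemma 2.3.** *There is a closed $\mathfrak t_2$-invariant surface*
$$W\subset Z\cap\{f_2>c,\ f_3<c,\ f_4<c\},$$
*two-sided in $Z$ and possibly empty or disconnected, such that:*

*(2.3.1) Along $K\setminus W$ there is a locally constant rational line $\ell\subset\mathfrak t_2$ complementary to $\mathfrak h_2$. On $K\cap\{f_2=c\}$ we have $f_1>c$ and $\ell=\mathfrak t_1$.*

*(2.3.2) Along $W$ there is also a locally constant rational line in $\mathfrak t_2$ complementary to $\mathfrak h_2$.*

*Proof.* For $x\in Z$, let $\mathcal L_x$ be the set of lines in $\mathfrak t_{2,x}$ complementary to $\mathfrak h_{2,x}$. Choose a basis $e_1,e_2$ of the lattice of Lemma 1.4 with $e_2\in\mathfrak h_{2,x}$. The elements of $\mathcal L_x$ are the lines $\mathbb R(e_1+ue_2)$, $u\in\mathbb R$, and such a line is rational exactly when $u\in\mathbb Q$. A different choice of basis changes the coordinate by
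$$u\mapsto\pm u+p,\qquad p\in\mathbb Z.\tag{2.3.3}$$
Thus $\mathcal L\to Z$ is a flat bundle of affine lines with structure group (2.3.3).

Let $K_0\subset K$ be the compact set where one of $f_2,f_3,f_4$ equals $c$. Then $K\setminus K_0$ is open in $Z$. We define a locally constant rational section $\sigma_0$ of $\mathcal L$ over $K_0$ as follows. On $K\cap\{f_2=c\}$ we have $f_1\ge1-3c>c$. Since $\mathfrak t_1$ has no zeros, we may take $\sigma_0=\mathfrak t_1$ there. By (2.2.3), the rest of $K_0$ consists of finitely many leaves, on which we use (2.2.4). By compactness, there is an integer $m\ge1$ such that all values of $\sigma_0$ lie in $\frac1m\mathbb Z$.

The section $\sigma_0$ extends as a locally constant section to a $\mathfrak t_2$-invariant neighborhood of $K_0$ in $Z$. Every $\mathfrak t_2$-orbit in $K\setminus K_0$ has finite holonomy, so $\mathcal L$ has a locally constant section on an invariant tube around it that misses $K_0$. Take a convex combination of these sections, using a $\mathfrak t_2$-invariant partition of unity. We obtain a smooth section $\sigma$ near $K$ that is locally constant along each orbit and equals $\sigma_0$ on $K_0$.

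By (2.3.3), the function
$$\tau=\cos(2\pi m\sigma)$$
is well defined. It is smooth and $\mathfrak t_2$-invariant, and it equals $1$ on $K_0$. Choose a regular value $b\in(-1,1)$ and put $W=K\cap\{\tau=b\}$. This is a compact regular level set in the $3$-manifold $K\setminus K_0$. Hence it is a closed two-sided invariant surface.

Where $\tau\ne-1$, there is a unique point of $\frac1m\mathbb Z$ nearest to $\sigma$. Where $\tau\ne1$, there is a unique point of $\frac1m(\mathbb Z+\frac12)$ nearest to $\sigma$. Both subsets of $\mathbb R$ are preserved by (2.3.3), so these points define locally constant rational sections $\ell_+$ and $\ell_-$, respectively.

For (2.3.1), take $\ell=\ell_+$ on $\{\tau>b\}$ and $\ell=\ell_-$ on $\{\tau<b\}$. Note that $\ell_+=\sigma_0$ on $K_0$. For (2.3.2), take $\ell_+$. ∎

The lines $\ell_+$ and $\ell_-$ span $\mathfrak t_2$, which is not free on $Z$. So they cannot be used at the same point of $Z$. The next lemma supplies a third direction to put between them.

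**Lemma 2.4.** *Each component $W'$ of $W$ has a neighborhood carrying a $3$-dimensional chart $\mathfrak s\supset\mathfrak t_2$ such that:*

*(2.4.1) $W'$ has arbitrarily small closed $\mathfrak s$-invariant tubular neighborhoods $N'$.*

*(2.4.2) $\mathfrak s$ is free on $N'\setminus Z$.*

*(2.4.3) $Z\cap N'=W'\times[-r,r]$. The slices are $\mathfrak s$-orbits, and the kernel of evaluation of $\mathfrak s$ on them is $\mathfrak h_2$.*

*Proof.* Use the metric of (1.5.3). The normal bundle of $W'$ in $M$ is $E=\mathbb R\oplus\nu$, where $\mathbb R$ is its trivial normal bundle in $Z$ and $\nu$ is the normal bundle of $Z$. Since $Z$ is totally geodesic, the normal connection preserves this splitting. Write $s$ for the coordinate on $\mathbb R$ and $\varrho$ for the norm on $\nu$.

The normal exponential map identifies a small tube $N'$ with $\{s^2+\varrho^2\le r^2\}$, and $Z\cap N'$ with the part where $\varrho=0$. The fields in $\mathfrak t_2$ become infinitesimal automorphisms of the vector bundle $E$ that preserve $s$, $\varrho$ and the connection.

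Locally choose generators $\theta$ of $\mathfrak h_2$ and $X$ of the line in (2.3.2), both primitive in the lattice. They are determined up to sign. The field $\theta$ rotates the fibers of $\nu$, and $X$ covers a nowhere vanishing Killing field on $W'$.

Let $Y$ be a local unit field on the surface $W'$ orthogonal to $X$. It too is determined up to sign. Let $\hat Y$ be its horizontal lift to $E$. The local flows of $\mathfrak t_2$ preserve $Y$ and the connection, so they preserve $\hat Y$. Hence
$$\mathfrak s=\mathbb RX\oplus\mathbb R\theta\oplus\mathbb R\hat Y$$
is a locally constant sheaf of commuting vector fields on $E$, with holonomy in $\{\pm1\}^3$.

Let $\tilde E=\mathbb R\oplus\tilde\nu$ be the holonomy cover, which is finite. There the three fields are globally defined. They generate an $\mathbb R^3$-action by vector bundle automorphisms preserving $s$ and $\varrho$.

The fields $X$ and $\hat Y$ project to a basis of $TW'$, while $\theta$ is vertical and is nonzero where $\varrho>0$. So the three fields are independent where $\varrho>0$. Each level set of $(s,\varrho)$ with $\varrho>0$ is a compact connected $3$-manifold, and is therefore a single orbit. Likewise, the level sets with $\varrho=0$ are $2$-dimensional orbits.

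The stabilizer $\Lambda'$ of a point with $\varrho>0$ is thus a lattice in $\mathbb R^3$. Since $\mathbb R^3$ is abelian, $\Lambda'$ fixes the whole orbit of that point, and hence a circle in every fiber of $\tilde\nu$. By linearity, $\Lambda'$ acts trivially on $\tilde E$. Therefore $\mathfrak s$ lifts to an effective action of the torus $\mathbb R^3/\Lambda'$ without fixed points. Properties (2.4.1)–(2.4.3) follow from the description of its orbits. ∎

Along a one-parameter family of two-dimensional orbits, any two choices can be connected.

**Lemma 2.5.** *Let $O\times[0,1]$ be a family of $2$-dimensional orbits of a $3$-dimensional chart $\mathfrak s$. Let $\mathfrak a$ and $\mathfrak a'$ be nonzero, free, locally constant rational subspaces of $\mathfrak s$ along $O\times\{0\}$ and $O\times\{1\}$. Then there are nonzero locally constant rational subspaces $\mathfrak b_0,\dots,\mathfrak b_q$ of $\mathfrak s$ along $O\times[0,1]$ such that $\mathfrak b_0$ extends $\mathfrak a$, $\mathfrak b_q$ extends $\mathfrak a'$, and each $\mathfrak b_i+\mathfrak b_{i+1}$ is free.*

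*Proof.* The holonomy group $\Phi$ of $\mathfrak s$ along $O\times[0,1]$ is finite. The kernel $\mathfrak h$ of evaluation is a locally constant rational line. Locally constant subspaces correspond to $\Phi$-invariant subspaces of one stalk, and the free ones are those that meet $\mathfrak h$ trivially. In particular, $\mathfrak a$ and $\mathfrak a'$ extend over $O\times[0,1]$.

An invariant inner product on $\mathfrak s/\mathfrak h\cong T_xO$ defines a flat metric on $O$, whose holonomy is the action of $\Phi$ on $\mathfrak s/\mathfrak h$. A closed flat surface is a torus or a Klein bottle, so this action is trivial or generated by a reflection. In either case $\mathfrak s/\mathfrak h$ contains an invariant rational line. Since $\mathfrak a$ and $\mathfrak a'$ embed equivariantly in $\mathfrak s/\mathfrak h$, they contain invariant rational lines $\lambda$ and $\lambda'$.

If $\lambda$ and $\lambda'$ have different images in $\mathfrak s/\mathfrak h$, take the chain $\mathfrak a,\lambda,\lambda',\mathfrak a'$. Otherwise $\lambda+\mathfrak h=\lambda'+\mathfrak h$ is an invariant rational plane. Let $\mu$ be an invariant rational complement of this plane, and take the chain $\mathfrak a,\lambda,\mu,\lambda',\mathfrak a'$. ∎

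### d. Proof of Theorem B

We enlarge the atlas $\mathcal A$ and then verify the hypothesis of Lemma 2.1.

Let $N$ be a union of disjoint closed tubes as in Lemma 2.4, one around each component of $W$. Take them so small that on $N$ we have $f_2>c$ and $f_3,f_4,f_5<c$, and that $S\cap N=Z\cap N$. In particular, $S\cap N\subset K$.

Form a new atlas $\mathcal A'$ from $\mathcal A$ by deleting $N$ from the domain of $\mathfrak t_1$ and adding the chart $(\operatorname{int}N,\mathfrak s)$. The new chart lies in the domain of $\mathfrak t_2$ and meets no other chart, so $\mathcal A'$ is regular.

Take the $\mathfrak s$-orbits as leaves in $N$, and keep the old leaves outside $N$. The old leaves that meet $N$ are $\mathfrak t_2$-orbits, and they lie in $\mathfrak s$-orbits. So the new graph is the union of the old graph and a compact set, and we have a leaf partition for $\mathcal A'$. By Lemma 2.4, the set $S$ is still saturated, and the stalks of $\mathcal A'$ are free outside $S$. From now on, subsheaves refer to $\mathcal A'$.

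Put
$$R'=R\cup(Z\cap\operatorname{int}N),\qquad Q=S\setminus R'.$$
The set $R'$ is open in $S$. It fibers over its leaf space, which is a $1$-manifold without boundary. The fibers are $2$-dimensional orbits of $3$-dimensional charts of $\mathcal A'$.

By (2.2.2), the compact set $Q$ is the disjoint union of $K\setminus\operatorname{int}N$ and finitely many leaves. Along $K\setminus\operatorname{int}N$, the line $\ell$ of (2.3.1) is a free subsheaf: it lies in $\mathfrak t_2$ where $f_2>c$, and it equals $\mathfrak t_1$ where $f_2=c$. Along each remaining leaf, (2.2.4) gives a free subsheaf, taking any $j$ with $f_j>c$. Thus there is a free subsheaf $\mathfrak a$ along $Q$. It extends to a free subsheaf along a saturated open neighborhood $V$ of $Q$ in $S$.

The image of $S\setminus V$ in the leaf space of $R'$ is compact. It therefore lies in the interior of a finite disjoint union $D$ of closed arcs and circles. Let $C_0$ be the complement in $S$ of the preimage of $\operatorname{int}D$. This is a compact saturated subset of $V$, and we assign $\mathfrak a$ to it.

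Divide each circle of $D$ into two arcs, and use (2.2.4) to choose free subsheaves along the two dividing leaves. Now the preimage of each arc is a product $O\times[0,1]$, with a free subsheaf prescribed at each end. Apply Lemma 2.5, and assign $\mathfrak b_i$ to
$$O\times\Big[\frac{i}{q+1},\frac{i+1}{q+1}\Big],\qquad i=0,\dots,q.$$

We have covered $S$ by finitely many compact saturated sets carrying free subsheaves. At any point of $S$, the subsheaves present either coincide or are two consecutive members of one chain. Hence (2.1.1) holds, and Lemma 2.1 gives a polarized regular atlas on $M$. ∎

### e. Proof of Theorems A and C

Let $\epsilon_0=\epsilon_0(5)$ be as in Theorem 1.2, and let $v_0$ be the volume of an $\epsilon_0$-ball in the unit $5$-sphere. By Günther's volume comparison, on a closed $5$-manifold with $|\sec|\le1$,
$$\operatorname{vol}(B(x,1))<v_0\quad\Longrightarrow\quad\operatorname{injrad}(x)<\epsilon_0.\tag{2.6}$$

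*Proof of Theorem A.* Put $\epsilon=\min\{\epsilon_0,v_0\}$. By (2.6), either hypothesis gives a metric with $|\sec|\le1$ and injectivity radius less than $\epsilon_0$ everywhere. Apply (1.2.1), Theorem B and (1.2.2), in this order. ∎

*Proof of Theorem C.* Let $\delta=\delta(5)$, $T=T(5,\rho)$ and $g(t)$ be as in Theorem 1.3. The scalar curvature of $g$ is at least $-20$, and the flow preserves this bound. Hence $d\operatorname{vol}_{g(T)}\le e^{20T}d\operatorname{vol}_g$.

The metric $g'=T^{-1}g(T)$ has $|\sec_{g'}|\le1$, and $B_{g'}(x,1)\subset B_g(x,1)$. Therefore
$$\operatorname{vol}_{g'}(B_{g'}(x,1))\le T^{-5/2}e^{20T}\operatorname{vol}_g(B_g(x,1)).$$
Put $\epsilon(\rho)=T^{5/2}e^{-20T}v_0$. By (2.6) and (1.2.1), $M$ has an F-structure of positive rank. Theorem B and (1.2.2) finish the proof. ∎

## Appendix

*Proof of (1.2.2)* (cf. [CG1, Section 3]). Take a polarized atlas, functions $f_k$ and a metric $g$ as in Lemma 1.5. Put $\phi_k=\psi(f_k)$, where $\psi\ge0$ is smooth, vanishes near $0$, and equals $1$ on $[\frac1n,1]$. Let $Q_k$ be the inverse of the restriction of $g$ to the $\mathfrak t_k$-orbits. By polarization, it is a smooth section of $\operatorname{Sym}^2TM$ over $U_k$. For $L\ge1$, define $g_L$ by
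$$g_L^{-1}=L^{-2}\Big(g^{-1}+\sum_k(e^{L\phi_k}-1)Q_k\Big).$$
At each point some $\phi_k$ equals $1$. Hence $\operatorname{vol}(g_L)\le L^ne^{-L/2}\operatorname{vol}(g)$, which tends to $0$ as $L\to\infty$. It remains to bound the curvature independently of $L$.

Given $x$, let $k$ be the largest index with $f_k(x)>0$. Near $x$, the function $\phi_j$ vanishes unless $f_j(x)>0$. Choose coordinates $(u,y)\in\mathbb R^{n-k}\times\mathbb R^k$ near $x$ in which the fields $\partial_{y_i}$ span $\mathfrak t_k$. All the data are independent of $y$, and
$$g_L=L^2\big(\bar g(u)+H(u)^{-1}(\omega,\omega)\big),\qquad \omega=dy+A(u)\,du,$$
$$H=Q_k+\sum_j(e^{L\phi_j}-1)Q_j.$$
Here $\bar g$ and $A$ do not depend on $L$.

Each $Q_j$ is a positive definite tensor on a constant subspace of $\mathbb R^k$. On a smaller neighborhood, therefore, $\pm\partial^\alpha Q_j\le CQ_j$ for $|\alpha|\le2$. Since $Q_j\le Q_k$, it follows that $\pm\partial^\alpha H\le CL^{|\alpha|}H$.

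At a point $u_0$, pass to the coordinates $u'=L(u-u_0)$ and $y'=LH(u_0)^{-1/2}y$. The matrix $H(u_0)^{-1/2}$ is bounded. So in these coordinates the coefficients of $g_L$, their first two derivatives and the inverse matrix are bounded at $u'=0$, uniformly in $L$ and $u_0$. Compactness of $M$ gives the curvature bound. ∎

*Proof that $\operatorname{MinVol}(J\times B)>0$* (following [Gr, Section 2]). Let $k=\dim B\ge2$ and $\Gamma=\pi_1(B)$. The volume class of $B$ is represented by an alternating $\Gamma$-invariant cocycle $z:\Gamma^{k+1}\to\mathbb R$, given by signed volumes of geodesic simplices with vertices in an orbit. Since $k\ge2$, the cocycle $z$ is bounded.

Let $g$ be any metric on $M=J\times B$ with $|\sec_g|\le1$. Lift it to the $\Gamma$-cover, and let $F$ be a bounded Borel fundamental domain. Put
$$w(x)=\int_F\max\{0,\min\{1,2-d(x,y)\}\}\,dy,\qquad w_\gamma(x)=w(\gamma^{-1}x).$$
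Then $\sum_\gamma w_\gamma\ge\operatorname{vol}B(x,1)$, and $\sum_\gamma|dw_\gamma|\le\operatorname{vol}B(x,2)$ almost everywhere. After mollifying $w$, both inequalities hold everywhere up to a factor $2$. By Bishop–Gromov, the equivariant partition of unity $\lambda_\gamma=w_\gamma/\sum_{\gamma'}w_{\gamma'}$ satisfies $\sum_\gamma|d\lambda_\gamma|\le C(n)$.

The Whitney form
$$\beta=\sum z(\gamma_0,\dots,\gamma_k)\,\lambda_{\gamma_0}\,d\lambda_{\gamma_1}\wedge\dots\wedge d\lambda_{\gamma_k}$$
descends to $M$, represents the pullback of the volume class of $B$, and satisfies $|\beta|\le C'(n)$. The Pontryagin form $p_1(g)$ is also bounded in terms of $n$. Since the real Pontryagin classes of $B$ vanish,
$$0<3\,|\operatorname{sign}(J)|\operatorname{vol}(B)=\Big|\int_Mp_1(g)\wedge\beta\Big|\le C''(n)\operatorname{vol}(M,g).\qquad∎$$
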